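# The Bochi–Mañé dichotomy for smooth quasiperiodic cocycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $SL(2,\mathbb R)$ cocycles, homotopic to a constant, over a Diophantine translation of $\mathbb T^d$. For $d\ge2$ we prove that every smooth cocycle that is not uniformly hyperbolic is a $C^\infty$ limit of cocycles with zero Lyapunov exponent. The exponent is therefore discontinuous at *every* nonuniformly hyperbolic cocycle of this kind. The same holds within the class of Schrödinger cocycles. For $d=1$ these statements hold in $C^r$ for $r<2$, which is sharp for Schrödinger cocycles. For generic smooth multi-frequency potentials and generic large couplings, the exponent vanishes on a dense subset of the spectrum and is discontinuous in the energy.

## 1. Introduction

Let $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Throughout, $\alpha\in\mathbb R^d$ is Diophantine: there are $\gamma,\tau>0$ with $\operatorname{dist}(m\cdot\alpha,\mathbb Z)\ge\gamma|m|^{-\tau}$ for all $m\in\mathbb Z^d\setminus\{0\}$. For continuous $A:\mathbb T^d\to SL(2,\mathbb R)$ put
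$$A_n(x)=A(x+(n-1)\alpha)\cdots A(x),\qquad L(A)=\inf_{n\ge1}\frac1n\int\log\|A_n(x)\|\,dx .$$
The cocycle is *uniformly hyperbolic* if $\|A_n(x)\|\ge ce^{cn}$ for some $c>0$, all $x$ and all $n\geq 1$. It is *nonuniformly hyperbolic* if this fails but $L(A)>0$.

The main examples come from the operators
$$(H^v(x)\phi)_n=\phi_{n+1}+\phi_{n-1}+v(x+n\alpha)\phi_n .$$
Their spectrum $\Sigma_v$ does not depend on $x$. We write $L(E,v)$ for the exponent of the Schrödinger cocycle $S(v-E)$, where
$$S(t)=\begin{pmatrix}-t&-1\\1&0\end{pmatrix}.$$

### Previous results

The Bochi–Mañé theorem [Bo] says that every continuous cocycle that is not uniformly hyperbolic is a $C^0$ limit of cocycles with zero exponent. Over hyperbolic base dynamics this fails in every Hölder topology [V].

For analytic quasiperiodic cocycles the exponent is continuous [BJ, B]. For nonconstant analytic $v$ and large $\lambda$, the exponent $L(E,\lambda v)$ is positive at all energies [H, SS, BG, B]. For $d=1$, continuity persists in the Gevrey classes $G^s$ with $s<2$ [K, CGYZ, W]. For general $d$ it persists for $s$ close to $1$ [P].

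Between these regimes, discontinuity has been established for specially constructed one-frequency examples.

- Wang and You found points of discontinuity in $C^\infty$ [WY1], and cocycles with positive exponent that are $C^\infty$ limits of cocycles with zero exponent [WY2].
- Ge, Wang, You and Zhao [GWYZ] found points of discontinuity in $G^s$, $s>2$, for frequencies of bounded type. Liang, Tao and You [LTY] extended this to almost every frequency.
- Xu and Zhang [XZ] found Gevrey potentials whose exponent is discontinuous in the energy.

In the opposite direction, positive exponents are dense in every regularity class [A]. Wang and Zhang [WZ, Theorem 1], following [Si, FSW], proved:

> **(WZ)** If $d=1$ and $v\in C^2$ has exactly two critical points, both nondegenerate, then $L(E,\lambda v)>\frac12\log\lambda$ for all $E$ and all sufficiently large $\lambda$.

The examples above locate the regularity at which *some* discontinuity appears. They have a very flat degeneracy built in, and they do not decide what happens at a given cocycle. We determine when the exponent is discontinuous at *every* nonuniformly hyperbolic cocycle. To our knowledge, no such statement was known in $C^r$ for any $r>0$ and any Diophantine frequency.

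### New results

For noninteger $r$, let $C^r$ denote the closure of $C^\infty$ in the Hölder norm. "Generic" is meant in the sense of Baire. Consider the condition
$$d\ge2\ \text{ and }\ 0\le r\le\infty,\qquad\text{or}\qquad d=1\ \text{ and }\ 0\le r<2. \tag{$*$}$$

**Theorem A.** *Assume $(*)$, and let $A\in C^r(\mathbb T^d,SL(2,\mathbb R))$ be homotopic to a constant. If $A$ is not uniformly hyperbolic, then it is a $C^r$ limit of cocycles with zero Lyapunov exponent.*

The exponent is upper semicontinuous, and it is continuous at uniformly hyperbolic cocycles. So in this homotopy class, **$L$ is $C^r$-continuous at $A$ if and only if $A$ is uniformly hyperbolic or $L(A)=0$**. Generic cocycles in the class satisfy this alternative.

The homotopy assumption cannot be dropped. Herman's cocycle $\operatorname{diag}(2,\frac12)R_{2\pi x_1}$, where $R_\vartheta$ is a rotation, is nonuniformly hyperbolic [H]. It is also monotonic, and hence a point of continuity in $C^\infty$ [AK].

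**Theorem B.** *Assume $(*)$.*

1. *If $v\in C^r(\mathbb T^d,\mathbb R)$ and $E\in\Sigma_v$, then $v$ is a $C^r$ limit of potentials $u$ with $L(E,u)=0$.*
2. *For generic $v\in C^r$, the set $\{E:L(E,v)=0\}$ is a dense $G_\delta$ subset of $\Sigma_v$.*

*If $(*)$ fails, that is, if $d=1$ and $r\ge2$, then both statements are false.*

For example, statement 1 applies in $C^\infty$ to $\lambda(\cos2\pi x_1+\cos2\pi x_2)$, for every $\lambda$ and every spectral energy. It applies to the almost Mathieu operator in $C^r$ for every $r<2$.

**Theorem C.** *Let $d\ge2$ and $2\le r\le\infty$. For generic $v\in C^r(\mathbb T^d,\mathbb R)$ there is a residual set of couplings $\lambda$, containing all nonzero rationals, for which $L(\cdot,\lambda v)$ vanishes on a dense subset of $\Sigma_{\lambda v}$. For all sufficiently large $\lambda$ in this set, $E\mapsto L(E,\lambda v)$ is discontinuous.*

Thus positivity at large coupling and continuity in the energy both fail generically for smooth multi-frequency potentials. In particular, (WZ) has no analogue on any nonempty open set of smooth potentials when $d\ge2$.

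### Outline of the proof

We work with localized eigenvalues of finite boxes, called *wells*, viewed as functions of the phase. Eigenvalues are periodic functions of the phase, and this prevents the gradients of the wells from all lying in a half-space (§4).

When $d\ge2$, a well can be moved along its level hypersurface. This gives arbitrarily many independent copies, which we line up on a single orbit.

A distant well with energy $t+\ell(z)$, where $z$ is the phase increment, shifts the energy of a given well by about $-b/(t+\ell(z))$, with $b$ tiny. Tuning $t$ makes any chosen term $c\,\ell(z)^s$ of this geometric series the first significant one. In this way we cancel Taylor coefficients to any order (§5).

A flat eigenvalue then lets us exchange expanding and contracting directions on the base of a tower (§6). This last mechanism goes back to [Bo, WY1]. The new point is that flatness can be created near an arbitrary nonuniformly hyperbolic cocycle.

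## 2. Reduction to one proposition

To treat Theorems A and B together, fix $p\ge1$ and let
$$X=\mathbb T^d\times\mathbb Z/p\mathbb Z,\qquad T(x,j)=(x+\alpha/p,\,j+1).$$
Each component carries the flat metric, and different components are at distance $d$. The Haar probability measure of a set $Y$ is written $|Y|$. The isometry $T$ is minimal and uniquely ergodic. There is $\kappa\ge1$ such that, for all $x\in X$ and $n\ge2$:

- **(D1)** the points $T^jx$, $0\le j\le n$, are $n^{-\kappa}$-separated;
- **(D2)** every orbit segment with at least $n^\kappa$ points is $1/n$-dense.

(D1) is immediate. For (D2), Fourier expansion shows that an average of a smooth function $f$ over $m$ successive translates by $\alpha$ differs from its mean by $O(\|f\|_{C^s}/m)$, for a fixed integer $s>\tau+d$. Apply this to a bump function of radius $1/n$.

For $u:X\to\mathbb R$ define $H^u(x)$, $\Sigma_u$ and $L(E,u)$ using the potential $u(T^nx)$. Put $L(u)=L(0,u)$, so that $L(E,u)=L(u-E)$. We use the following standard facts (see [D]).

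- $L$ is upper semicontinuous in $C^0$. The Hausdorff distance between $\Sigma_u$ and $\Sigma_{u'}$ is at most $\|u-u'\|_\infty$.
- (Johnson [J].) $0\notin\Sigma_u$ if and only if $S(u)$ is uniformly hyperbolic.
- (Thouless formula.) $L(E,u)=\int\log|E-E'|\,d\nu(E')$ for a probability measure $\nu$ on $\Sigma_u$.
- (Furman [F].) Every continuous cocycle over $T$ satisfies $\limsup_n\sup_x\frac1n\log\|A_n(x)\|\le L(A)$.

Sections 3–6 prove the following statement.

**Proposition 2.1.** *Assume $(*)$ with $r<\infty$. Let $v\in C^\infty(X)$ satisfy $0\in\Sigma_v$ and $L(v)>0$. Then there are $v_N\in C^\infty(X)$ with $v_N\to v$ in $C^r$ and*
$$\limsup_{N\to\infty}L(v_N)\le(1-4^{-d-2})L(v).$$

We first deduce Theorems A and B from it.

**Lemma 2.2.** *If $\operatorname{dist}(E,\Sigma_u)\le s^2$ with $0<s\le1$, there is $E'\in\Sigma_u$ with $|E'-E|\le s$ and $L(E',u)\le(1+s)L(E,u)$.*

*Proof.* Suppose that $E$ lies in a gap, possibly unbounded, and let $E_1$ be the nearest endpoint. By the Thouless formula, $L(\cdot,u)$ is concave on the closed gap. If a second endpoint lies within $s$ of $E$, then one of the two endpoints has exponent at most $L(E,u)$. Otherwise the gap extends a distance $s$ beyond $E$. Concavity and $L\ge0$ then give $L(E,u)\ge\frac{s}{s+s^2}L(E_1,u)$. ∎

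**Proof of Theorem B(1), on any $X$.** We may take $E=0$. The set $\mathcal N=\{v\in C^r(X):0\in\Sigma_v\}$ is closed. Its smooth elements are dense in it: approximate by a smooth function, then subtract a small constant.

The continuity points of the upper semicontinuous function $L|_{\mathcal N}$ are residual in $\mathcal N$. It suffices to show that $L$ vanishes at each such point $v_*$.

Suppose that $L(v_*)>0$, and take a smooth $v\in\mathcal N$ near $v_*$. Apply Proposition 2.1. If $r=\infty$, use a finite order large enough for the neighborhood in question. Since $\operatorname{dist}(0,\Sigma_{v_N})\to0$, Lemma 2.2 lets us subtract constants tending to zero so that $v_N\in\mathcal N$, without increasing $\limsup L(v_N)$. As $v$ is arbitrarily close to $v_*$, this contradicts continuity at $v_*$. ∎

**Proof of Theorem A.** If $\begin{pmatrix}a&b\\c&e\end{pmatrix}\in SL(2,\mathbb R)$ and $e\ne0$, then
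$$\begin{pmatrix}a&b\\c&e\end{pmatrix}=S\Big(\frac{1-b}e\Big)\,S(e)\,S\Big(\frac{1+c}e\Big).$$
Subdivide a homotopy from the identity to $A$, and smooth the intermediate maps. This writes $A$ as a finite product of $C^r$ maps that are uniformly close to the identity. Hence $A=S(v_{p-1})\cdots S(v_0)$ for some $p$ and some $v_j\in C^r(\mathbb T^d)$.

Put $v(x,j)=v_j(x-j\alpha/p)$ for $0\le j<p$. The $p$-step transfer matrix of $v$ at $(x,0)$ is $A(x)$, so $0\in\Sigma_v$ by Johnson's theorem. By the previous proof, $v$ is a $C^r$ limit of potentials with zero exponent. Their $p$-step transfer matrices have zero exponent and converge to $A$ in $C^r$. ∎

**Proof of the rest of Theorem B.** For an open interval $I$ with rational endpoints and $n\ge1$, consider the open sets
$$\mathcal V_I=\{v:\Sigma_v\cap I\ne\emptyset\},\qquad \mathcal U_{I,n}=\{v:L(E,v)<1/n\text{ for some }E\in I\}.$$
By statement 1, $\mathcal G=\bigcap_{I,n}(\mathcal U_{I,n}\cup\mathcal V_I^c)$ is a dense $G_\delta$.

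If $v\in\mathcal G$ and $E\in\Sigma_v$, there are $E_n\to E$ with $L(E_n,v)\to0$. By Lemma 2.2 we may take $E_n\in\Sigma_v$. So each set $\{E\in\Sigma_v:L(E,v)<1/n\}$ is open and dense in $\Sigma_v$. Since $L>0$ off the spectrum, statement 2 follows.

Now let $d=1$ and $r\ge2$. The argument just given shows that statement 1 implies statement 2 for any $r$. If statement 2 held, then for generic $v$ the function $L(\cdot,\lambda v)$ would have a zero for every positive integer $\lambda$. This contradicts (WZ), whose hypothesis defines a nonempty open set. ∎

## 3. Finite boxes

### 3.1. Algebraic identities

For a real sequence $V$ on an integer interval $J=[a,b]$, let $H_J$ be the matrix with diagonal $V$ and with entries $1$ next to the diagonal. Put $G_J=H_J^{-1}$ and $M_J=S(V_b)\cdots S(V_a)$. When $V_n=u(T^nx)$ we write $H_J^u(x)$, and so on. An empty interval has determinant $1$ and contributes no Green function term.

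The entries of $M_J$ are $\pm\det H_{J'}$, where $J'$ is $J$ with none, one or both endpoints removed. Cramer's rule gives
$$|G_J(i,j)|=\frac{|\det H_{[a,i-1]}\,\det H_{[j+1,b]}|}{|\det H_J|}\qquad(i\le j).\tag{3.1}$$
Applying the resolvent identity twice gives, for $m<m'$,
$$G_{[1,m']}(1,1)-G_{[1,m]}(1,1)=(\det H_{[1,m]})^{-2}\,G_{[1,m']}(m+1,m+1).\tag{3.2}$$
We estimate derivatives in $x$ by iterating
$$\partial G=-G(\partial H)G,\qquad\partial\log|\det H|=\operatorname{tr}(G\,\partial H).\tag{3.3}$$

For an interval $\Lambda\ni0$, put $\Lambda^\pm=\{n\in\Lambda:\pm n>0\}$ and
$$F^u_\Lambda(x)=u(x)-G_{\Lambda^-}(-1,-1)-G_{\Lambda^+}(1,1).$$
This is the Schur complement of $H_\Lambda^u(x)$ onto the site $0$. Define $\phi$ by $\phi_0=1$ and $\phi|_{\Lambda^\pm}=-G_{\Lambda^\pm}\delta_{\pm1}$. Then
$$H_\Lambda\phi=F_\Lambda\delta_0,\qquad\nabla F_\Lambda(x)=\sum_n\phi_n^2\,\nabla u(T^nx).\tag{3.4}$$
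The second formula follows by differentiating $F_\Lambda=\langle\phi,H_\Lambda\phi\rangle$.

More generally, mark sites $n_0<\dots<n_m$ in an interval $\Lambda$. Let $\Delta_0,\dots,\Delta_{m+1}$ be the complementary intervals, and suppose that $\|G_{\Delta_j}\|\le\Gamma$ for all $j$. The Schur complement $\mathcal J$ onto the marked sites is tridiagonal. Its diagonal entries and squared off-diagonal entries are
$$e_j=V_{n_j}-G_{\Delta_j}(n_j-1,n_j-1)-G_{\Delta_{j+1}}(n_j+1,n_j+1),\qquad b_j=(\det H_{\Delta_j})^{-2}.\tag{3.5}$$
Block elimination gives
$$\det H_\Lambda=\det\mathcal J\prod_j\det H_{\Delta_j},\qquad\|G_\Lambda\|\le\Gamma+(1+2\Gamma)^2\|\mathcal J^{-1}\|.\tag{3.6}$$

### 3.2. Conventions

Until the end of §6, fix $v$ and $r$ as in Proposition 2.1, and put $L_0=L(v)$ and $\theta=1/(4\kappa)$. Fix an integer $k\ge1$ with $r<k+1$, taking $k=1$ if $d=1$.

All objects constructed below depend on an integer $N\to\infty$. A quantity is

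- *moderate* if it is $O(N^a)$ for some $a$;
- *appreciable* if its absolute value is at least $N^{-a}$ for some $a$;
- *negligible* if it is $O(N^{-a})$ for every $a$.

"Choose $\eta$ small" means that $\eta=N^{-a}$, where $a$ is sufficiently large in terms of the exponents already chosen. The number of such choices is finite and independent of $N$.

A smooth potential $u$ is *admissible* if $\|u-v\|_{C^{k+1}}=o(N^{-\theta})$. In particular, its derivatives up to order $k+1\ge2$ are bounded. We often use the following consequence of rescaling a bump function.

**(P)** Given a $\rho$-separated set, we can add to $u$, on the $\rho/4$-ball about each of its points, a prescribed polynomial of degree at most $k$ with coefficients at most $\eta$. The change is supported in the $\rho/2$-balls and has $C^{k+1}$ norm $O(\eta\rho^{-k-1})$. If $\rho$ is appreciable and $\eta$ is small or negligible, admissibility is preserved.

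### 3.3. Barriers

Furman's theorem, continuity and submultiplicativity give the following bound. For every $\varepsilon>0$ there are $C_\varepsilon,\eta_\varepsilon>0$ such that, for all $x$ and $J$,
$$\sup_{n\in J}|V_n-v(T^nx)|\le\eta_\varepsilon\quad\Longrightarrow\quad\|M_J\|\le C_\varepsilon e^{(L_0+\varepsilon)|J|}.\tag{3.7}$$
Call $V$ *close* on $J$ if $\sup_{n\in J}|V_n-v(T^nx)|\le N^{-\theta}$ for some $x$.

**Lemma 3.1.** *There is a negligible $\epsilon_N$ with the following property. Let $V$ be close on an interval $J$ of $N$ sites, and let $\phi_{n+1}+\phi_{n-1}+V_n\phi_n=0$ at the interior sites of $J$. Then some $c,c+1\in J$ satisfy $|\phi_c|+|\phi_{c+1}|\le\epsilon_N\|\phi\|_{\ell^2(J)}$.*

*Proof.* Fix $\beta>0$, and put $l=\lceil\beta\log N\rceil$ and $\varepsilon=\theta/(4\beta)$. Some $l$-step transfer matrix of $v$ has norm at least $e^{L_0l}$. Hence $|\det H_I^v(y)|\ge e^{L_0l}/2$ for some $y$ and some interval $I$ with $l-2\le|I|\le l$.

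By (D2), the interior of $J$ contains a translate $I'=[a,b]$ of $I$ on which $V$ differs from the diagonal of $H^v_I(y)$ by $O(N^{-\theta})$. Change the diagonal entries one at a time. By (3.7), the determinant changes in total by
$$O\big(lN^{-\theta}e^{(L_0+\varepsilon)l}\big)=o(e^{L_0l}).$$
So $|\det H_{I'}|\ge e^{L_0l}/3$.

For $n$ within distance $1$ of the center of $I'$, (3.1) and (3.7) give $|G_{I'}(n,a)|+|G_{I'}(n,b)|=O(N^{1-\beta L_0/2})$. Moreover,
$$\phi_n=-G_{I'}(n,a)\phi_{a-1}-G_{I'}(n,b)\phi_{b+1}.$$
Since $\beta$ is arbitrary, the best constant $\epsilon_N$ is negligible. ∎

The *outer mass* of a unit vector $\psi$ on an interval is the sum of $\psi_n^2$ over the first $N$ and the last $N$ sites. In an orthonormal basis, at most $6N$ vectors have outer mass greater than $1/3$.

**Lemma 3.2.** *Let $V$ be close on $J=[a,b]$, with $|J|\ge2N$.*

*(a) If $\epsilon_N\|G_J\|\le1/e$, then $|\det H_J|^{-1}\le e^{1-|J|/N}\|G_J\|$.*

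*(b) Suppose that $0$ is an eigenvalue of $H_J$ at distance at least $\sigma$ from the others. If its unit eigenvector $\psi$ has outer mass at most $1/2$, then $|\psi_a|,|\psi_b|\le2\epsilon_N/\sigma$.*

*Proof.* (a) Let $\phi=G_J\delta_b$ and $s_n=\|\phi1_{[a,n]}\|$. For $a\le n\le b-N$, apply Lemma 3.1 on $[n+1,n+N]$. Since $\|H_J(\phi1_{[a,c]})\|\le|\phi_c|+|\phi_{c+1}|$, we get
$$s_n\le s_c\le\epsilon_N\|G_J\|\,s_{n+N}\le s_{n+N}/e .$$
Iterate, using $s_a=|\det H_J|^{-1}$ and $s_b\le\|G_J\|$.

(b) Apply Lemma 3.1 on the first $N$ sites. Put $\psi'=\psi1_{[a,c]}$ and $t=\|\psi'\|^2\le1/2$. Then $\|H_J\psi'\|\le\epsilon_N$ and $\psi'-t\psi\perp\psi$. Hence
$$\psi_a^2/2\le t(1-t)=\|\psi'-t\psi\|^2\le(\epsilon_N/\sigma)^2 .$$
The other endpoint is treated in the same way. ∎

## 4. Wells

The eigenvalues of $H^u_J(x)$ are simple, so they are smooth functions on $X$.

**Definition.** A *well* of an admissible potential $u$ consists of a point $y$, an interval $J$ of moderate length at least $2N$, and an eigenvalue $E=o(N^{-\theta})$ of $H_J^u(y)$, such that:

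- $E$ is separated from the other eigenvalues by an appreciable $\sigma\le1$;
- its unit eigenvector $\psi$ has outer mass at most $1/3+o(1)$.

We call $E$ the *energy* of the well and $g=\nabla E(y)=\sum_n\psi_n^2\nabla u(T^ny)$ its *slope*.

By Lemma 3.2(b), $\psi$ is negligible at the endpoints of $J$. So $\psi$, extended by zero, is an approximate eigenvector of every larger box, with negligible error. Replacing $(y,J)$ by $(T^ny,J-n)$, we can always *center* a well, so that $0\in J$ and $\psi_0^2\ge1/|J|$.

Wells $(y_i,J_i)$ are *independent* if the points $T^ny_i$, over all pairs $(i,n)$ with $n\in J_i$, are appreciably separated. First-order perturbation theory gives three operations.

**(W1)** Change $y$, and $u$ in $C^{k+1}$, by at most $\eta$, where $\eta=o(\min(\sigma,N^{-\theta}))$. The well continues to a well. Its energy changes by $O(\eta)$, and its eigenvector and slope change by $O(\eta/\sigma)$.

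**(W2)** Suppose that $|g|\ge\mu$, where $\mu\le1$, and that $|h|\le\mu^2\sigma/N$. Moving $y$ by at most $2|h|/\mu$ in the direction $\pm g$ changes the energy by exactly $h$ and the slope by $O(\mu/N)$.

**(W3)** In an independent family, the slopes can be changed separately by arbitrary vectors of small norm, without changing the energies or eigenvectors. Indeed, center the wells and add linear functions at the points $y_i$ using (P).

The next lemma is a weak form of Minami's estimate [M]. We prove it by spectral averaging, in the spirit of [CGK].

**Lemma 4.1.** *Let $u$ be admissible, $K$ moderate, and $\eta,\zeta>0$ appreciable. There are a smooth $u'$ with $\|u'-u\|_{C^{k+1}}\le\eta$, an appreciable $\sigma$, and a set $Y\subset X$ with $|Y|\le\zeta$, such that the eigenvalues of $H^{u'}_{[1,K]}(x)$ are $\sigma$-separated for $x\notin Y$.*

*Proof.* Take bump functions $\chi_i$ with moderate $C^{k+1}$ norms such that the sets $\{\chi_i=1\}$ cover $X$. Require their supports to have bounded overlap and diameter less than $K^{-\kappa}$. Choose $\eta'$ small, and put $u'=u+\sum\xi_i\chi_i$ with the $\xi_i$ independent and uniform in $[0,\eta']$.

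Fix $x$, and let $(E_j,\psi_j)$ be the ordered eigenpairs. For $1\le n\le K$, let $O_n$ be the $\sigma$-neighborhood of the spectrum of the matrix with row and column $n$ deleted.

Choose $i$ with $\chi_i(T^nx)=1$. By (D1), $\xi_i$ affects only the $n$-th diagonal entry. So $O_n$ does not depend on $\xi_i$, and $\partial E_j/\partial\xi_i=\psi_j(n)^2$. By interlacing, as $\xi_i$ varies the $E_j$ move monotonically through intervals with disjoint interiors. Therefore
$$\mathbb E\sum_j\psi_j(n)^2\,1_{O_n}(E_j)\le2K\sigma/\eta'.$$
If $E_{j+1}-E_j<\sigma$, interlacing gives $E_j\in O_n$ for every $n$. Summing over $n$ shows that such a $j$ exists with probability at most $2K^2\sigma/\eta'$. Take $\sigma=\zeta\eta'/(2K^2)$ and apply Fubini's theorem. ∎

The following lemma is where the assumption $d\ge2$ enters.

**Lemma 4.2 (copies).** *Let $d\ge2$. Take a list of a fixed number of wells of $u$, with energy $0$ and appreciable slopes. Repetitions are allowed. By moving their base points we can make them independent, keeping the energies $0$ and changing the slopes by less than any prescribed appreciable amount.*

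*Proof.* Treat the wells one at a time. The current base point $y$ must be moved to an appreciable distance from a set $\Pi$ of moderate cardinality, determined by the earlier wells.

Choose $\eta$ small, so that in particular $|\nabla E-g|\le|g|/10$ on $B(y,\eta)$. Take a unit vector $w\perp g$. For each $|t|\le\eta/2$, the function $s\mapsto E(y+tw+sg/|g|)$ changes sign on $[-\eta/2,\eta/2]$.

Equally spaced values of $t$ give $\#\Pi+1$ zeros of $E$ at mutual distances at least $\eta/(\#\Pi+1)$. One of these zeros is at least half that distance from $\Pi$. Move $y$ there. ∎

**Lemma 4.3.** *Some admissible potential has $d$ independent wells of energy $0$ whose slopes satisfy $\max_i|g_i\cdot w|\ge\mu_0$ for all unit vectors $w$, with $\mu_0\le1$ appreciable.*

*Proof.* Since $0\in\Sigma_v$, there is a unit vector $\phi\in\ell^2(\mathbb Z)$ with $\|H^v(x)\phi\|\le1/N$. Choose a residue class modulo $N$ on which $\sum(\phi_n^2+\phi_{n+1}^2)\le2/N$, and cut $\phi$ at the corresponding bonds. One of the pieces, once normalized, is a unit vector $\phi'$ supported on $N$ consecutive sites with $\|H^v(x)\phi'\|=O(N^{-1/2})$.

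By (D2), for every $x$, every interval of $3N$ sites therefore supports a unit vector $\phi''$ with $\|H^v(x)\phi''\|=O(N^{-2\theta})$. Using intervals at mutual distance at least $3$, we see that $H^v_{[1,N^3]}(x)$ has at least $N^2/5$ eigenvalues of size $O(N^{-2\theta})$.

This remains true after applying Lemma 4.1 with $\eta=1/N$ and $\zeta=1/2$. Since $N^2/5>6N$, any $x\notin Y$ gives a well. Subtract its energy from the potential, and make its slope appreciable by (W3). This finishes the case $d=1$.

If $d\ge2$, take $d$ independent copies by Lemma 4.2. Let $\mathbf g$ be the $d\times d$ matrix of their slopes, and choose $\eta$ small. Some $t\in[0,\eta]$ satisfies $|\det(\mathbf g+t\,\mathrm{Id})|\ge(\eta/4d)^d$. By (W3) we can replace $\mathbf g$ by $\mathbf g+t\,\mathrm{Id}$, whose inverse is moderate. ∎

We now remove the absolute value in Lemma 4.3.

**Proposition 4.4.** *Some admissible potential has $q=2d(d+1)$ wells of energy $0$, not necessarily distinct, such that for an appreciable $\mu>0$,*
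$$\min_j|g_j|\ge\mu,\qquad\max_j g_j\cdot w\ge\mu\quad\text{for every unit vector }w.$$

*Proof.* **Choice of parameters.** Start with the potential $u$ and the centered wells $(y_i,J_i)$ of Lemma 4.3. Their slopes satisfy $|g_i|\ge\mu_0$. Choose $\rho$ small, and put $B_i=B(y_i,\rho)$ and $b=\mu_0\rho/10$. The balls $T^nB_i$ with $n\in J_i$ are pairwise disjoint.

Suppose that $\|u'-u\|_{C^{k+1}}\le b$. By (W1), the $i$-th well continues over $B_i$ to a well of $u'$. Its energy $E^{(i)}$ satisfies $|\nabla E^{(i)}-g_i|\le\mu_0/10$, and so $|E^{(i)}(y_i+z)-g_i\cdot z|\le2b$.

Consider a segment of length $\rho$, parallel to $g_i$, centered at $y_i+z$ with $z\perp g_i$ and $|z|\le\rho/2$. On it, $E^{(i)}$ takes every value in $[-b,b]$. Since its gradient is bounded, there is a constant $c>0$ such that
$$|\{y\in B_i:E^{(i)}(y)\in I\}|\ge c\rho^{d-1}|I|\quad\text{for all intervals }I\subset[-b,b].\tag{4.1}$$

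Put
$$\zeta=c\rho^{d-1}b,\qquad\mu=\mu_0\zeta/N,\qquad K=\lceil N/\mu\rceil+8\max_i|J_i|.$$
Take $u'$, $\sigma$ and $Y$ from Lemma 4.1, with $\|u'-u\|_{C^{k+1}}\le b$ and $|Y|\le\mu$. Partition $[-b,b]$ into equal intervals $I$ of appreciable length at most $\mu^2\sigma/N$.

Let $(E_j(x),\psi_j(x))$ be the eigenpairs of $H^{u'}_{[1,K]}(x)$. Call $(x,j)$ *good* if $x\notin Y$ and $\psi_j(x)$ has outer mass at most $1/3$. Good pairs with energy in $[-b,b]$ are wells. The pairs that are not good have total measure at most $K|Y|+6N\le7\mu K$.

**Claim.** *For some $I$ in the partition, every unit vector $w$ admits a good pair with $E_j(x)\in I$ and $w\cdot\nabla E_j(x)>\mu$.*

Suppose not, and choose an offending vector $w_I$ for each $I$. Define
$$\Phi(x,j)=\sum_I1_I(E_j(x))\;w_I\cdot\nabla E_j(x).$$
Each $1_I(E_j)\nabla E_j$ is almost everywhere the gradient of a Lipschitz function on $X$. Hence $\int\Phi(x,j)\,dx=0$. Also, $\Phi$ is bounded, and $\Phi\le\mu$ on good pairs. It follows that
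$$\sum_j\int|\Phi|\,dx=2\sum_j\int\Phi^+\,dx=O(\mu K).\tag{4.2}$$

We now bound the same quantity from below. For each $I$ choose $i=i(I)$ with $|g_i\cdot w_I|\ge\mu_0$. Let $Z_I$ be the set of $y\in B_i$ for which $E^{(i)}(y)$ lies in the middle half of $I$. These sets are disjoint, and by (4.1) their union has measure at least $\zeta$.

Suppose that $x\notin Y$, $K/4\le n\le3K/4$ and $T^nx\in Z_I$. The eigenvector of the $i(I)$-th well at $T^nx$, placed on $n+J_{i(I)}$, is an approximate eigenvector of the large box with negligible error. By $\sigma$-separation, it is negligibly close to some $\pm\psi_j(x)$. For this $j$ we have $E_j(x)\in I$ and $|\Phi(x,j)|\ge\mu_0/2$.

For fixed $x$, different values of $n$ give vectors with disjoint supports, because the balls $T^{n'}B_i$, $n'\in J_i$, are disjoint. So they give different indices $j$. Therefore
$$\sum_j\int|\Phi|\,dx\ge\frac{\mu_0}2\cdot\frac K3\,(\zeta-\mu)\ge\frac{N\mu K}{12}.$$
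This contradicts (4.2) for large $N$ and proves the claim.

**Conclusion.** Fix such an $I$, and consider the slopes of norm greater than $\mu$ of good pairs with energy in $I$. Their convex hull contains the open ball of radius $\mu$.

By Carathéodory's theorem, each of the $2d$ signed coordinate vectors of length $\mu/2$ is a convex combination of $d+1$ of these slopes. This selects $q$ wells with $\max_jg_j\cdot w\ge\mu/(2\sqrt d)$ for all unit $w$.

Subtract the midpoint of $I$ from $u'$, and bring all $q$ energies to $0$ by (W2). The slopes change by $O(\mu/N)$. The proposition follows, with $\mu/(4\sqrt d)$ in place of $\mu$. ∎

**Corollary 4.5.** *If $d=1$, some admissible potential has two independent wells of energy $0$ with appreciable slopes of opposite signs.*

*Proof.* Proposition 4.4 gives two such wells $(y_\pm,J_\pm)$, except for independence. Raise both energies to $h$ by (W2). As $h$ increases, the base points move in opposite directions, at speeds bounded below. So $y_+-y_-$ sweeps an arc of appreciable length.

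Only moderately many values of $y_+-y_-$ give a coincidence $T^ny_+=T^{n'}y_-$ with $n\in J_+$ and $n'\in J_-$. Choose $h$ so that $y_+-y_-$ is at appreciable distance from all of them, and subtract $h$ from the potential. ∎

## 5. Creating a flat point

### 5.1. Lining up wells on one orbit

**Lemma 5.1.** *Let $m$ be fixed. Suppose that an admissible potential has independent wells $(y_j,J_j)$, $0\le j\le m$, with energy $0$ and slopes $g_j$. Let $\eta_0>0$ be appreciable. Then there is an integer $a_*\ge2$ with the following property.*

*For any fixed integers $a_0,\dots,a_{m+1}\ge a_*$, there are an admissible $u$, a point $x_*$, and an interval $\Lambda$ with marked sites $0=n_0<\dots<n_m$, such that at $x_*$, in the notation (3.5):*

1. *$N^{a_j}\le|\Delta_j|\le2N^{a_j}$, and $\|G_{\Delta_j}\|$ is moderate;*
2. *$e_j(x_*)$ is negligible, and $\nabla e_j(x_*)=t_jg_j'$, where $t_j\ge1$ is moderate and $|g_j'-g_j|\le\eta_0$.*

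*Proof.* Center the wells and choose $\eta$ small. Choose $a_*\geq 2$ with $N^{a_*}\ge\eta^{-\kappa}+2\max|J_j|$, and put $x_*=y_0$. By (D2), we can choose $\Lambda$ and the marked sites so that the $\Delta_j$ have the required lengths and $\operatorname{dist}(T^{n_j}x_*,y_j)\le\eta$.

Apply (P) to the points $T^ny_j$, $n\in J_j$. Add constants of size $O(\eta)$ so that the new potential at $T^{n_j+n}x_*$ equals the old potential at $T^ny_j$. Now $(T^{n_j}x_*,J_j)$ is a well of energy $0$, with the original eigenvector and with slope $g_j+O(\eta)$.

Next choose $\eta'$ small. Some $t\in[0,\eta']$ is at distance at least $\eta'/(4|\Lambda|)$ from the spectra of all the $H_{\Delta_j}(x_*)$. Subtracting $t$ from the potential gives assertion 1.

The wells now have energy $-t$. By (D1) and (P), we can change the diagonal entries at the marked sites separately, without affecting the other sites of $\Lambda$. The derivative of the $j$-th energy with respect to the entry at $n_j$ stays at least $1/(2|J_j|)$. So a change of at most $2t|J_j|$ restores that energy to $0$. Since $\eta$ and $\eta'$ are small, the slopes are still within $\eta_0/2$ of the $g_j$.

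Let $\psi$ be the eigenvector of the $j$-th well, placed on $n_j+J_j$. Let $\phi$ be the vector in (3.4) for the box $\Delta_j\cup\{n_j\}\cup\Delta_{j+1}$, normalized by $\phi_{n_j}=1$. The vector $H\psi$ is negligible, and the resolvents on $\Delta_j$ and $\Delta_{j+1}$ are moderate. Hence $\phi-\psi/\psi_{n_j}$ is negligible. Assertion 2 follows from (3.4), with $t_j=\psi_{n_j}^{-2}$. ∎

### 5.2. Changing one Taylor coefficient

In the situation of Lemma 5.1, identify functions with their $k$-jets in $z=x-x_*$. Statements about the size of a jet refer to all its coefficients. By (3.3) and Lemma 3.2(a),
$$e_j\text{ and }b_j/b_j(0)\text{ are moderate},\qquad\exp(-O(N^{a_j}))\le b_j(0)\le\exp(-N^{a_j-1}).\tag{5.1}$$
Here $b_j$ is defined by (3.5) for all $0\le j\le m+1$.

By (D1) and (P), **we may add any negligible jet to any $e_j$**. This preserves admissibility, and it leaves the other $e_i$ and all the $H_{\Delta_i}$ unchanged near $x_*$.

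Say that a number or a jet has *level $a$* if its size is at most $\exp(O(N^a))$. Moderate jets have level $1$, whatever their exponent.

Let $D_{i,j}$ be the determinant of the block of $\mathcal J$ with indices $i,\dots,j$, with $D_{i,i-1}=1$ and $D_{i,i-2}=0$. These jets are moderate. Put
$$F_{i,j}=D_{i,j}/D_{i+1,j}.$$
Then $F_{i,i}=e_i$ and $F_{0,m}=F_\Lambda$. Adding a jet to $e_i$ adds the same jet to $F_{i,j}$.

For $a\ge1$, call $[i,j]$ *regular of level $a$* if $a\ge a_{i+1},\dots,a_j$ and the jet $1/D_{i+1,j}$ exists and has level $a$. A single index is regular of every level. Regularity of $[i,j]$ does not involve $e_i$.

**Lemma 5.2.** *Let $[i,j]$ and $[j+1,l]$ be regular of level $a$, and let $a_{j+1}\ge a+2$. Suppose that $F_{j+1,l}$ has negligible constant term and moderate linear part $\ell$. Let $1\le s\le k$, and let $c$ be a real number of level $a$, with $c\ge0$ if $s$ is odd.*

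*After adding a suitable negligible constant to $e_{j+1}$, the interval $[i,l]$ is regular of level $a_{j+1}$, and*
$$F_{i,l}-F_{i,j}-c\,\ell^s\quad\text{is negligible in all degrees at most }s.$$

*Proof.* If $|c|<e^{-N}$, replace $c$ by $e^{-N}$. This changes $c\ell^s$ negligibly. The standard identities for tridiagonal determinants,
$$D_{i,l}=D_{i,j}D_{j+1,l}-b_{j+1}D_{i,j-1}D_{j+2,l},$$
$$D_{i,j-1}D_{i+1,j}-D_{i,j}D_{i+1,j-1}=b_{i+1}\cdots b_j,$$
give
$$F_{i,l}=F_{i,j}-\frac WP,\qquad D_{i+1,l}=D_{i+1,j}\,D_{j+2,l}\,P,\tag{5.2}$$
where
$$W=\frac{b_{i+1}\cdots b_{j+1}}{D_{i+1,j}^2},\qquad P=F_{j+1,l}-b_{j+1}\frac{D_{i+1,j-1}}{D_{i+1,j}}.$$

We have $W(0)>0$. By the sign condition on $c$, there is a real $t$ with $(-t)^{s+1}=W(0)/c$. By (5.1),
$$\exp(-O(N^{a_{j+1}}))\le|t|\le\exp\Big(-\frac{N^{a+1}}{2(k+1)}\Big).$$
In particular, the product of $t$ with any jet of level $a$ is negligible. The same is true of $b_{j+1}$.

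Add a negligible constant to $e_{j+1}$ so that $P(0)=t$. This does not change $W$ or $F_{i,j}$. Regularity of $[i,l]$ follows from (5.2) and the lower bound on $|t|$.

Write $P=t+\tilde P$. The jets $\tilde P$ and $W/W(0)$ have level $a$, and
$$-\frac WP=c\,\frac W{W(0)}\sum_{n=0}^k(-t)^{s-n}\tilde P^{\,n}.$$
The terms with $n<s$ are negligible. The terms with $n>s$ vanish in degrees at most $s$. In those degrees, the term with $n=s$ equals $c$ times the $s$-th power of the linear part of $P$. This is $c\ell^s$ up to a negligible error. ∎

### 5.3. Cancelling the whole jet

**Proposition 5.3.** *There are an admissible $u$, a point $x_*$, an interval $\Lambda\ni0$ of moderate length, and a number $R\ge e^N$, such that at $x_*$,*
$$\|G_{\Lambda^\pm}\|\le R,\qquad|\det H_{\Lambda^\pm}|\ge R^{N/3},$$
*and the $k$-jet of $F^u_\Lambda$ vanishes.*

*Proof.* We will specify the wells and the exponents $a_1,\dots,a_m$ in Lemma 5.1. In both cases below, put $a=\max(a_1,\dots,a_m)$ and $a_0=a_{m+1}=a+3$. We make negligible changes to the $e_j$ so that $[0,m]$ is regular of level $a$ and $F_{0,m}$ is negligible.

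**The case $d=1$.** Here $k=1$. Use the two wells of Corollary 4.5, with $m=1$, $\eta_0$ small and $a_1=a_*+2$. The number $c=-e_0'(0)/e_1'(0)$ is positive and moderate. Lemma 5.2 with $s=1$ makes $F_{0,1}$ negligible.

**The case $d\ge2$.** The $s$-th powers of linear forms span the homogeneous polynomials of degree $s$. So we can fix linear forms $\ell_1,\dots,\ell_h$ and degrees $1\le s_1\le\dots\le s_h\le k$ such that, for each $1\le s\le k$, the powers $\ell_\nu^s$ with $s_\nu=s$ form a basis of that space. These choices do not depend on $N$.

Put $m=h(q+1)$, and divide $[1,m]$ into $h$ consecutive blocks $[i_\nu,i_\nu+q]$. To the last $q$ indices of each block, assign the $q$ wells of Proposition 4.4. To the index $0$ and to each $i_\nu$, assign any one of these wells.

Make the whole list independent by Lemma 4.2, changing the slopes by at most $\mu/4$. Apply Lemma 5.1 with $\eta_0=\mu/4$ and
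$$a_{i_\nu+j}=a_*+2j\quad(1\le j\le q),\qquad a_{i_\nu}=a_*+2q+2\nu .$$

*Step 1: each block can be given the linear part $\ell_\nu$ or $-\ell_\nu$, as we choose.* Write $i=i_\nu$. The convex hull of $g'_{i+1},\dots,g'_{i+q}$ contains the ball of radius $\mu/2$. Identifying linear forms with vectors, we find moderate $c_j\ge0$ with
$$\nabla e_i(0)+\sum_{j=1}^qc_j\nabla e_{i+j}(0)=\pm\ell_\nu .$$
For $j=1,\dots,q$ in turn, apply Lemma 5.2 to $[i,i+j-1]$ and $[i+j,i+j]$, with $s=1$ and $c=c_j$. Then add a negligible affine function to $e_i$. The block is now regular of level $a_*+2q$, and the $1$-jet of $F_{i,i+q}$ is exactly $\pm\ell_\nu$.

*Step 2: attach the blocks in order.* Suppose that $[0,i_\nu-1]$ is regular of level $a_{i_\nu}-2$, which is true for $\nu=1$. Let $c$ be any real number of that level. By Step 1 and Lemma 5.2, we can attach the next block so that, in degrees at most $s_\nu$,
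$$F_{0,i_\nu+q}=F_{0,i_\nu-1}+c\,\ell_\nu^{s_\nu}+\text{negligible}.$$
If $s_\nu$ is odd and $c<0$, we use $-\ell_\nu$ and $|c|$. The enlarged interval is regular of level $a_{i_\nu}$, so the process continues.

Initially $F_{0,0}=e_0$ has negligible constant term. Suppose that the current jet is negligible in degrees less than $s$ when we reach the blocks with $s_\nu=s$. Expand its degree $s$ part in the basis $\{\ell_\nu^s\}$. The coefficients have the current level, so these blocks can cancel them. Doing so changes the lower degrees only negligibly. After the last block, $F_{0,m}$ is negligible.

**Conclusion in both cases.** Subtract the negligible jet $F_{0,m}$ from $e_0$. Then the $k$-jet of $F_\Lambda$ vanishes.

Put $R=\exp(N^{a+1})$. We have $\Lambda^-=\Delta_0$, and the Schur complement of $H_{\Lambda^+}$ onto $n_1,\dots,n_m$ is the block $[1,m]$ of $\mathcal J$. By regularity and Cramer's rule, the inverse of this block has level $a$. By (5.1), every $|\det H_{\Delta_j}|$ is at least $1$, and for $j=0$ and $j=m+1$ it is at least $R^{N/2}$. Both bounds now follow from (3.6). ∎

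## 6. Proof of Proposition 2.1

Take $u,x_*,\Lambda,R$ from Proposition 5.3. In this section, the exponent in $R^{O(1)}$ is bounded independently of $N$.

**Step 1: flatten on a ball.** Fix $C_0\ge2$ with $C_0(k+1-r)>k+2$. Put $\delta=R^{-C_0}$ and $B=B(x_*,\delta)$. For $x\in2B$, and after any shift of the potential by a constant of size at most $R^{-2}$, a Neumann series gives
$$\|G_{\Lambda^\pm}\|\le2R,\qquad|\det H_{\Lambda^\pm}|\ge\tfrac12R^{N/3}.\tag{6.1}$$
By (3.3), the derivatives of $F_\Lambda^u$ of order $k+1$ are $O(R^{k+2})$ on $2B$. By Taylor's theorem, those of order $j\le k+1$ are $O(R^{k+2}\delta^{k+1-j})$.

Let $\chi$ be a rescaled bump function, equal to $1$ on $B$ and supported in $2B$. Put $u_1=u-\chi F_\Lambda^u$. The Leibniz rule and interpolation give
$$\|u_1-u\|_{C^r}=O(R^{k+2}\delta^{k+1-r})\to0,\qquad\|u_1\|_{C^{k+1}}=O(R^{k+2}).$$
By (D1), points of $2B$ do not return to $2B$ within $|\Lambda|$ steps. So the matrices $H_{\Lambda^\pm}(x)$ are unchanged for $x\in B$, and $F_\Lambda^{u_1}=0$ on $B$.

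**Step 2: choose a tower.** Put
$$Q=\lceil(4/\delta)^\kappa\rceil,\qquad\Omega=[-Q,Q],\qquad\rho=(2Q)^{-\kappa}/10 .$$
Choose a maximal family of points $y_i\in\frac12B$ such that the balls $T^nB(y_i,2\rho)$, $|n|\le Q$, are pairwise disjoint. By (D1), any single point has this property.

By maximality, the balls $T^nB(y_i,4\rho)$ with $|n|\le2Q$ cover $\frac12B$. By (D2), those with $|n|\le3Q$ cover $X$. Hence $U_0=\bigcup_iB(y_i,\rho)$ satisfies
$$|U_0|\ge4^{-d}/(7Q).$$
Let $\chi_0$ be a smooth function equal to $1$ on $U_0$ and supported in $\bigcup_iB(y_i,2\rho)\subset B$, with $\|\chi_0\|_{C^{k+1}}=O(\rho^{-k-1})$.

**Step 3: avoid resonances in the long boxes.** Put $\eta=\rho^{k+1}R^{-k-4}$ and $\sigma=\eta/(4Q^3)$. For each $x$, the $\sigma$-neighborhood of the spectra of $H^{u_1}_{\Omega^\pm}(x)$ has length at most $4Q\sigma$. By Fubini's theorem, there is $t\in[0,\eta]$ such that, for $u_2=u_1-t$, the set
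$$X'=\{x:\|G^{u_2}_{\Omega^\pm}(x)\|\le1/\sigma\text{ for both signs}\}$$
has measure at least $1-Q^{-2}$.

Since $F_\Lambda^{u_1}=0$ on $B$, the resolvent identity and (6.1) give $\|F_\Lambda^{u_2}\|_{C^{k+1}(B)}=O(\eta R^{k+3})$. Therefore
$$\|\chi_0F^{u_2}_\Lambda\|_{C^{k+1}}=O(1/R).$$

On a neighborhood of $X'$ of radius $R^{-O(1)}$, the two resolvents $G^{u_2}_{\Omega^\pm}$ have norm at most $2/\sigma$. Let $\chi_1$ be a smooth function supported in that neighborhood and equal to $1$ on $X'$, with $\|\chi_1\|_{C^{k+1}}\le R^{O(1)}$. By (3.2) and its mirror image, together with (3.3) and (6.1),
$$\|\chi_0\chi_1(F^{u_2}_\Omega-F^{u_2}_\Lambda)\|_{C^{k+1}}\le R^{-2N/3+O(1)}\to0 .$$

Define
$$v_N=u_2-\chi_0F^{u_2}_\Lambda-\chi_0\chi_1\,(F^{u_2}_\Omega-F^{u_2}_\Lambda).$$
Then $v_N$ is smooth and $v_N\to v$ in $C^r$.

Put $U=U_0\cap X'$. For $x\in U$ we have $v_N(x)=u_2(x)-F_\Omega^{u_2}(x)$. By disjointness of the tower, $v_N(T^nx)=u_2(T^nx)$ for $0<|n|\le Q$. Hence
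$$F^{v_N}_\Omega=0\ \text{ on }U,\qquad\frac{4^{-d}}{8Q}\le|U|\le\frac1Q .$$

**Step 4: estimate the exponent.** Let $x\in U$, and use the potential $v_N$. By (3.4), there is $\phi$ with $H_\Omega\phi=0$, $\phi_0=1$ and $|\phi_{\pm Q}|\le1/\sigma$.

Let $M_-=M_{[-Q,-1]}$ and $M_+=M_{[0,Q]}$, and let $\xi$ be the unit vector along $(\phi_0,\phi_{-1})$. Then
$$\|M_+\xi\|\le1/\sigma,\qquad\|M_-^{\mathsf T}\xi^\perp\|=\|M_-^{-1}\xi\|\le1/\sigma .$$
Insert $\mathrm{Id}=\xi\xi^{\mathsf T}+\xi^\perp(\xi^\perp)^{\mathsf T}$ between the factors of $M_\Omega=M_+M_-$. For fixed $\varepsilon>0$ and large $N$, (3.7) gives
$$\|M_\Omega\|\le\sigma^{-1}\big(\|M_-\|+\|M_+\|\big)\le R^{O(1)}e^{(L_0+\varepsilon)(|\Omega|-Q)}.$$

Along almost every orbit, the visits to $U$ have frequency $|U|$, and the windows $n+\Omega$ around these visits are disjoint. Use the last bound on the windows and (3.7) between them. This yields
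$$L(v_N)\le(L_0+\varepsilon)(1-Q|U|)+O(|U|\log R).$$
Here $Q|U|\ge4^{-d-2}$, and $|U|\log R\le(\log R)/Q\to0$. Let $N\to\infty$ and then $\varepsilon\to0$. ∎

This completes the proofs of Theorems A and B.

## 7. Proof of Theorem C

We need a spectral energy at which the exponent stays positive. For $d=1$, a result of the following kind is due to Bjerklöv [Bj]. In this section $X=\mathbb T^d$.

**Proposition 7.1.** *Suppose that $v\in C^2(\mathbb T^d)$ attains its maximum at a single point, and that this maximum is nondegenerate. Then $L(\max\Sigma_{\lambda v},\lambda v)\ge1$ for all large $\lambda$.*

*Proof.* Put $u=\max\Sigma_{\lambda v}-\lambda v$. Conjugation by $(-1)^n$ shows that $H^u(x)\ge0$ for all $x$, and that the exponent in question is $L(u)$. In particular $u\ge0$. Set
$$R_n=\lambda^{4^n},\qquad l_n=\lfloor R_n^{1/(20\kappa)}\rfloor,\qquad\gamma_n=1+2^{-n},\qquad F_n=F^u_{[-l_n,l_n]}.$$
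We construct open convex sets $B_0\supset B_1\supset\cdots$, possibly empty, with $\operatorname{diam}B_n\le R_n^{-1/10}$, such that:

- **(a$_n$)** if $T^jx\notin B_n$ for all $j\in J$, then $\|G_J(x)\|\le R_n$ and $\det H_J(x)\ge R_n^{-1}e^{\gamma_n|J|}$;
- **(b$_n$)** $\nabla^2F_n\ge\gamma_n\mathrm{Id}$ on $B_n$.

By (D1), successive visits to $B_n$ are more than $2l_n$ steps apart. So (a$_n$) ensures that $F_n$ is defined on $B_n$.

Let $B_0$ be the ball of diameter $\lambda^{-1/10}$ about the maximum of $v$. Outside $B_0$ we have $u\ge c\lambda^{4/5}$. This gives (a$_0$), with the stronger bound $\|G_J\|=O(\lambda^{-4/5})$. By (3.3), $\nabla^2F_0=\nabla^2u+o(1)$ on $B_0$, which gives (b$_0$).

Assume (a$_n$) and (b$_n$). We have $F_n\ge0$ on $B_n$, because $F_n$ is a Schur complement of a nonnegative matrix. By (b$_n$), the set
$$B_{n+1}=\{x\in B_n:F_n(x)<1/R_n\}$$
is convex and has diameter at most $(8/R_n)^{1/2}\le R_{n+1}^{-1/10}$.

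Suppose that the orbit avoids $B_{n+1}$ on $J$. Mark its $m\le1+|J|/l_n$ visits to $B_n$, and form the Schur complement $\mathcal J$. By (a$_n$), its off-diagonal entries are at most $R_ne^{-l_n}$ in absolute value.

Compare each diagonal entry with the corresponding value of $F_n$, using (3.2). The right side of (3.2) is positive here. So an adjacent interval shorter than $l_n$ only increases the entry, while a longer one decreases it by at most $R_n^3e^{-2l_n}$. Hence $\mathcal J\ge1/(2R_n)$.

By (3.6), $\|G_J\|\le R_n^4$ and
$$\det H_J\ge(2R_n)^{-m}R_n^{-m-1}e^{\gamma_n(|J|-m)}\ge R_n^{-1-3m}e^{\gamma_n|J|}\ge R_{n+1}^{-1}e^{\gamma_{n+1}|J|}.$$
This is (a$_{n+1}$). By (3.2) and (3.3), on $B_{n+1}$ we have
$$\|\nabla^2(F_{n+1}-F_n)\|\le R_n^{O(1)}e^{-2l_n}\le2^{-n-1},$$
which gives (b$_{n+1}$). All these inequalities hold for every $n$ once $\lambda$ is large.

Finally, (a$_n$) applies to $J=[1,l_n]$ outside a set of phases of measure at most $l_n|B_n|$, which tends to $0$. Since $\|M_J\|\ge\max(1,\det H_J)$, we get $L(u)\ge1$. ∎

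**Proof of Theorem C.** Let $\mathcal G$ be the dense $G_\delta$ from the proof of Theorem B. A generic $v$ satisfies the hypothesis of Proposition 7.1, and has $\lambda v\in\mathcal G$ for every nonzero rational $\lambda$. For such $v$, the set $\{\lambda:\lambda v\in\mathcal G\}$ is a dense $G_\delta$.

For $\lambda$ in this set, the zeros of $L(\cdot,\lambda v)$ are dense in $\Sigma_{\lambda v}$. If $\lambda$ is also large, the exponent is at least $1$ at $\max\Sigma_{\lambda v}$. It is therefore discontinuous at that energy. ∎
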